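\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
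\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\epsilon}

\title[Exact Triangles of Arbitrary Distance]{Surgery Exact Triangles of Arbitrary Distance in Instanton Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove exact triangles, over any coefficient ring, which relate the instanton homology of any two integer surgeries on a knot to the singular instanton homology of the knot with local coefficients. The triangles of Floer and Bhat occur at distances one and two. We also show that the knot homology is the direct limit of the homologies of large surgeries. As an application, we prove that Kronheimer and Mrowka's concordance invariant $s^\#$ equals Baldwin and Sivek's invariant $\nu^\#$, as conjectured by Daemi, Imori, Sato, Scaduto and Taniguchi.
\end{abstract}

\maketitle

\section{Introduction}

Dehn surgery enters instanton homology through Floer's exact triangle \cite{flo, sca}, in which the three slopes are pairwise at distance one. Two triangles are known for a pair of slopes at distance two. In the first, the third term is a sum of two instanton groups of the ambient manifold. It is due to Culler, Daemi and Xie \cite{cdx} and Daemi, Miller Eismeier and Lidman \cite{dml}, and was extended to all coefficient rings by Li and Ye \cite{ly}. In the second, due to Bhat \cite{bhat}, the third term is Kronheimer and Mrowka's singular instanton homology of the knot \cite{kmknot}. Bhat's triangle connects the singular theory with the non-singular one. It has been used to detect 2-torsion \cite{ly-torsion, bly} and to compute the homology of dual knots \cite{ye}.

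We show that these three triangles belong to one family, which has members at every distance. Let $K$ be a framed knot in a closed connected oriented 3-manifold $Y$, and let $Y_n$ be the result of $n$-surgery on $K$. For $\ep \in \Z/2$, write $I^\#_\ep(Y_n)$ for framed instanton homology with the bundle dual to $\ep$ times the core of the surgery torus, and $I^\#_\ep(Y)$ for the group with the bundle dual to $\ep K$. The 2-handle cobordism from $Y_n$ to $Y_{n+1}$ gives maps
\[
x : I^\#_\ep(Y_n) \to I^\#_\ep(Y_{n+1}), \qquad y : I^\#_\ep(Y_n) \to I^\#_{\ep+1}(Y_{n+1}),
\]
whose signs are fixed in Section~\ref{sec:signs}. Holonomy along $K$ defines a local system $\Gamma$ over $\Z[T^{\pm1}]$, as in \cite{yaft}. For a $\Z[T^{\pm1}]$-module $N$, we write $I^\#(Y,K;N)$ for singular instanton homology with coefficients in $\Gamma \otimes N$. The usual group $I^\#(Y,K;\Z)$ is the case $N = \Z[T]/(T-1)$.

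\begin{theorem}[see Theorem~\ref{thm:main}] \label{thm:intro}
Let $R$ be a commutative ring, and let $p = \sum_{m=0}^k p_m T^m \in R[T]$ with $k \geq 0$ and $p_0, p_k$ units. Let $i, j \in \{0,1\}$ and put $d = 2k+i+j$. For all $n$ and $\ep$ there is an exact triangle of $R$-modules
\begin{equation*}
\begin{tikzcd}[column sep=-4em]
I^\#_\ep(Y_n; R) \arrow[rr, "\psi"] & & I^\#_{\ep+j}(Y_{n+d}; R) \arrow[dl, "f"] \\
& I^\#(Y, K; R[T]/(p)) \oplus I^\#_1(Y;R)^{\oplus i} \oplus I^\#_0(Y;R)^{\oplus j} \arrow[ul] &
\end{tikzcd}
\end{equation*}
in which the components of $f$ are cobordism maps and
\[
\psi = x^i y^j \sum_{m=0}^k p_m\, x^{2m} y^{2k-2m}.
\]
\end{theorem}

For $k=0$ we get Floer's triangle and the first of the distance two triangles above. For $p = T-1$ and $i=j=0$ we get Bhat's. To our knowledge all cases with $d \geq 3$ are new; the simplest has third term $I^\#(Y,K;\Z) \oplus I^\#_1(Y;\Z)$. Iterating the known triangles gives only a filtration on the third term, with undetermined differentials and extensions.

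The theorem also gives more than was known at distance two. Bhat proves a triangle over $\Z[T^{\pm1}]$, but its horizontal arrow is defined by a zigzag, and is identified with a combination of cobordism maps only at $T=1$ \cite[Theorem 5.1]{bhat}. We show that this arrow can be taken to be $x^2 - Ty^2$, and that the sequence on homology is exact with both of Bhat's other maps unchanged (Proposition~\ref{prop:third}). For general $p$, we describe the third map only as a connecting homomorphism.

The proof of Theorem~\ref{thm:intro} rests on the following description of the knot homology. Let $\phi : I^\#_\ep(Y_n;\Z) \to I^\#(Y,K;\Z[T^{\pm1}])$ be the map of the 2-handle cobordism from $Y_n$ to $Y$ in which the co-core is singular.

\begin{theorem}[see Theorem~\ref{thm:main}] \label{thm:limit}
For every commutative ring $R$, the maps $T^m \phi$ on $I^\#_\ep(Y_{n+4m};R)$ induce an isomorphism
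\[
\varinjlim \Big( I^\#_\ep(Y_n;R) \xrightarrow{x^2y^2} I^\#_\ep(Y_{n+4};R) \xrightarrow{x^2y^2} \cdots \Big) \cong I^\#(Y,K;R[T^{\pm1}]).
\]
The variable $T$ acts on the limit as $x^2/y^2$.
\end{theorem}

The same algebra gives a surgery formula over $\Z$. Let $V_k$ be the free abelian group on $1, T, \dots, T^k$ if $k \geq 0$, and on $T^{k+1}, \dots, T^{-1}$ if $k<0$; thus $V_{-1}=0$. We let $1$ and $T$ act as maps $V_{k-1} \to V_k$ by multiplying and then discarding the monomials outside $V_k$.

\begin{theorem}[see Theorem~\ref{thm:main}] \label{thm:formula}
Let $C_n^\ep$ be the complex which computes $I^\#_\ep(Y_n;\Z)$. For every $k \in \Z$ there is, up to a grading shift, a chain homotopy equivalence
\[
C^\ep_{n+2k} \simeq \Cone\big( x^2 - Ty^2 : C^\ep_{n-2} \otimes V_{k-1} \to C^\ep_n \otimes V_k \big).
\]
\end{theorem}

We use the triangles of Floer and Bhat as input, and do not reprove them. The only further analysis is a blow-up formula at a point of the singular surface, proved by counting reducibles of least energy as in \cite{kr, yaft, ds}. The idea of combining Floer's triangle with relations coming from spheres of square $-1$ and $-2$ appears in \cite{ly}. Knot homologies have been obtained as direct limits before in the sutured setting \cite{evz, li}, where the maps are bypass maps. In Heegaard Floer theory there are triangles of arbitrary distance \cite{os, nahm}, whose third term is built from the homology of a closed 3-manifold.

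Our application concerns knots in $S^3$. Baldwin and Sivek \cite{bs} defined integers $r_0(K)$ and $\nu^\#(K)$ from the dimensions of the groups $I^\#(S^3_n(K))$ in characteristic zero. Li and Ye \cite{ly} defined versions $r_\F(K)$ and $\nu^\#_\F(K)$ over any field $\F$. The invariant $\nu^\#$ gives rise to concordance invariants $\tau^\#$ and $\varepsilon^\#$ \cite{bs, bs2}. In the singular theory there is Kronheimer and Mrowka's invariant $s^\#$ \cite{kmras}, along with the invariants $\widetilde{s}$ and $\widetilde{\varepsilon}$ of Daemi, Imori, Sato, Scaduto and Taniguchi \cite{disst}. The second part of the next theorem proves \cite[Conjecture 1.6]{disst}.

\begin{theorem} \label{thm:concordance}
Let $K$ be a knot in $S^3$.
\begin{enumerate}[label=(\roman*)]
\item For every field $\F$, the module $I^\#(S^3,K;\F[T^{\pm1}])$ has rank two, and its torsion submodule has dimension $r_\F(K)$ over $\F$.
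\item We have $s^\#(K) = \nu^\#(K)$, $\widetilde{s}(K) = \tau^\#(K)$ and $\widetilde{\varepsilon}(K) = \varepsilon^\#(K)$.
\end{enumerate}
\end{theorem}

\subsection{Motivation}

The picture in this subsection is heuristic and is not used in the proofs.

In \cite[\S 1.1]{bhat}, the filling $Y_n$ is represented by an arc $L_n$ in the pillowcase and the singular knot by a circle $L_{\mathrm{tr}}$. The Dehn twist about $L_{\mathrm{tr}}$ carries $L_n$ to $L_{n+2}$. This configuration is familiar from mirror symmetry for $\PP^1$. There the arcs $L_{2k}$ correspond to the line bundles $\cO(k)$, and the circle with a local system of holonomy $\tau$ corresponds to the skyscraper sheaf at the point $T = \tau$.

One therefore expects the knot exterior to define a complex of sheaves on $\PP^1$, with $x^2$ and $y^2$ playing the role of homogeneous coordinates. Theorem~\ref{thm:intro} should then come from the sequence
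\[
0 \to \cO \xrightarrow{\ p\ } \cO(k) \to \cO_{\{p=0\}} \to 0,
\]
and Theorem~\ref{thm:limit} from allowing poles of any order at $0$ and $\infty$. Theorem~\ref{thm:formula} reflects Beilinson's description of sheaves on $\PP^1$ by pairs of linear maps \cite{bei}. The square roots $x$ and $y$ appear because $0$ and $\infty$ should be treated as orbifold points of order two.

\subsection{Organisation}
Section~\ref{sec:applns} deduces Theorem~\ref{thm:concordance} from the other three theorems. Section~\ref{sec:instantons} sets up notation and states the known triangles in the form we need. In Section~\ref{sec:prelim} we state the general result, Theorem~\ref{thm:main}, and describe the cobordisms involved. The blow-up formula is proved in Section~\ref{sec:moduli}. Section~\ref{sec:proof} begins with the homological algebra and then proves Theorem~\ref{thm:main}.

\section{Proof of Theorem \ref{thm:concordance}} \label{sec:applns}

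We begin with the results we take from the literature. An immersed cobordism between knots induces a map on $I^\#(S^3,-;\Q[T^{\pm1}])$, defined by blowing up the double points and taking the proper transform. We write $\doteq$ for equality up to a unit, and $U$ for the unknot.

\begin{proposition} \label{prop:facts}
The following hold for knots in $S^3$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(\cite{bs}, \cite[Theorem 1.1]{ly})} For both values of $\ep$ and all $n \neq \nu^\#_\F(K)$,
\[
\dim I^\#_\ep(S^3_n(K);\F) = r_\F(K) + |n - \nu^\#_\F(K)|.
\]
In characteristic zero, $r_\F = r_0$ and $\nu^\#_\F = \nu^\#$.
\item \textup{(\cite[\S 3.1]{kmras})} For a connected oriented immersed cobordism $S$ between knots, let $\det S \in \Q[T^{\pm1}]$ be the determinant of the induced map between the torsion-free quotients, which have rank two.
\begin{itemize}
\item An embedded cobordism of genus $g$ from $U$ to $U$ has determinant $\doteq (T-1)^{2g}$.
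\item If $S$ has $a$ positive double points, and $S'$ is embedded with the same ends and genus, then $\det S \doteq (1-T^2)^{2a} \det S'$.
\item If $S$ is an embedded cobordism of genus $g$ from $U$ to $K$, then $s^\#(K) = 2g - \ord_{T=1} \det S$. \qed
\end{itemize}
\end{enumerate}
\end{proposition}

Our $T$ is the variable $u$ of \cite{kmras}, up to inversion. The first item in (b) is the relation $p(u)q(u) = 4u^{-1}(u-1)^2$ there. The second holds because $S$ and $S'$ are homotopic, and a positive twist or finger move multiplies the map by $1-T^2$ while a negative twist does not change it. The third is the definition of $s^\#$. We make no use of the comparison with Rasmussen's invariant, which was withdrawn in the corrigendum to \cite{kmras}.

The plan is to read off $r_\F$ from a sheaf on $\PP^1$. We then compute the degree of $\det S$ for the trace of a crossing change by passing to large surgeries.

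\begin{proof}[Proof of Theorem~\ref{thm:concordance}(i)]
Put $H_n = I^\#_0(S^3_n(K);\F)$ and fix $n$. On the projective line over $\F$ with coordinate $T$, consider
\[
\alpha = x^2 - Ty^2 : H_{n-2} \otimes \cO(-1) \to H_n \otimes \cO, \qquad \cF = \ker \alpha \oplus \coker \alpha .
\]
Apply Theorem~\ref{thm:intro} with $R = \F[\tau^{\pm1}]$, $p = T - \tau$ and $i=j=0$. Since $\ker \alpha$ is locally free, it identifies $I^\#(S^3,K;\F[T^{\pm1}])$ with the module of sections of $\cF$ over $\PP^1 \setminus \{0,\infty\}$.

The space $V_k \otimes \F$ is the \v{C}ech cohomology of $\cO(k)$. So Theorem~\ref{thm:formula} identifies $H_{n+2k}$ with the hypercohomology of the two-term complex $\alpha \otimes \cO(k)$. On a curve this has dimension $h^0(\cF(k)) + h^1(\cF(k))$. Write $\cF$ as the sum of a torsion sheaf of dimension $t$ over $\F$ and line bundles $\cO(a_1), \dots, \cO(a_\rho)$. For $|k|$ large, Proposition~\ref{prop:facts}(a) gives
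\[
t + \sum_{m=1}^\rho |k + a_m + 1| = r_\F(K) + |n + 2k - \nu^\#_\F(K)|.
\]
Comparing slopes gives $\rho = 2$. Adding the constant terms for $k \gg 0$ and $k \ll 0$ gives $t = r_\F(K)$.

It remains to show that $\cF$ has no torsion at $0$ or $\infty$. Suppose that its torsion at $0$ has $t_0$ cyclic summands. The Smith normal form of $\alpha$ at $0$ shows that the map $x^2 : H_{n-2} \to H_n$ satisfies
\[
\dim \ker x^2 + \dim \coker x^2 = \rho + 2t_0 .
\]
By Floer's triangle, each factor $x$ has $\dim \ker x + \dim \coker x = \dim I^\#_1(S^3;\F) = 1$. The left side is therefore at most $2$, and $t_0=0$. The same argument with $y$ applies at $\infty$.
\end{proof}

Next, let $\gamma$ be an unknot disjoint from $K$, with linking number $\ell$. Let $K' \subset S^3$ be the image of $K$ after $(-1)$-surgery on $\gamma$. The trace of this surgery, with singular surface $[0,1] \times K$, induces a map
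\[
z : I^\#(S^3,K;\F[T^{\pm1}]) \to I^\#(S^3,K';\F[T^{\pm1}]).
\]

\begin{proposition} \label{prop:twist}
If $\ell$ is even, the map induced by $z$ between the torsion-free quotients is injective, and its cokernel has dimension $\ell^2 + \nu^\#_\F(K) - \nu^\#_\F(K')$ over $\F$.
\end{proposition}

\begin{proof}
The same handle induces maps
\[
z_n : H_n^\ep = I^\#_\ep(S^3_n(K);\F) \longrightarrow H_n'^{\,\ep} = I^\#_\ep(S^3_{n+\ell^2}(K');\F).
\]
Up to sign, they commute with the maps in Floer's triangle and satisfy $z\phi = \phi z_n$; see Lemma~\ref{lem:relations}. For large $n$, Proposition~\ref{prop:facts}(a) forces Floer's triangles for $x$ and for $y$ to be short exact sequences
\[
0 \to H^\ep_n \to H^{\ep'}_{n+1} \to I^\#_e(S^3;\F) \to 0,
\]
and the same holds for $K'$. On the last term, the handle induces the map of $([0,1] \times S^3) \# \CPbar$ with a bundle whose evaluation on the exceptional sphere is $e\ell \equiv 0 \pmod 2$. This map is an isomorphism by Lemma~\ref{lem:ordinary}.

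Fix a large $n$. By Theorem~\ref{thm:limit}, the subspaces $F_m = T^m\phi(H^0_{n+4m})$ for $m \geq 0$ form an increasing exhaustive filtration of $I^\#(S^3,K;\F[T^{\pm1}])$, and $F_m \cong H^0_{n+4m}$. Define $F'_m$ in the same way for $K'$. By the previous paragraph, $z$ maps $F_m$ into $F_m'$ and induces isomorphisms $F_{m+1}/F_m \to F'_{m+1}/F'_m$. Hence $z$ has the same kernel and cokernel as $z_n$, and
\[
\dim \coker z - \dim \ker z = \big(r_\F(K') + n + \ell^2 - \nu^\#_\F(K')\big) - \big(r_\F(K) + n - \nu^\#_\F(K)\big).
\]
By Theorem~\ref{thm:concordance}(i), the torsion submodules contribute $r_\F(K') - r_\F(K)$ to this index. The map on the torsion-free quotients accounts for the rest. Its kernel is a finite-dimensional submodule of a free module, and so vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concordance}(ii)]
For non-zero $q \in \Q[T^{\pm1}]$, put $\deg q = \dim_\Q \Q[T^{\pm1}]/(q)$.

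Let $S$ be the trace of a sequence of crossing changes from $U$ to $K$, and suppose it has $a$ positive double points. The blown-up trace of one crossing change is a cobordism as in Proposition~\ref{prop:twist}, with $\gamma$ encircling the two strands. The number $|\ell|$ is the intersection number of the proper transform with the exceptional sphere, so it is $2$ at a positive double point and $0$ at a negative one. Since $\nu^\#(U)=0$, we get
\[
\deg \det S = 4a - \nu^\#(K).
\]

Let $\Sigma$ be an embedded cobordism of genus $g$ from $U$ to $K$. Following it by an embedded cobordism from $K$ to $U$ shows that $\det \Sigma$ divides a power of $T-1$. Therefore
\[
\deg \det \Sigma = \ord_{T=1} \det \Sigma = 2g - s^\#(K).
\]
Now precede $S$ by an embedded cobordism of genus $g$ from $U$ to $U$, and compare the result with $\Sigma$. Proposition~\ref{prop:facts}(b) gives
\[
(T-1)^{2g} \det S \doteq (1-T^2)^{2a} \det \Sigma .
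\]
Taking degrees, $2g + 4a - \nu^\#(K) = 4a + 2g - s^\#(K)$. Thus $s^\# = \nu^\#$.

By \cite[Theorem 1.1]{disst}, $s^\# = 2\widetilde{s} - \widetilde{\varepsilon}$, where $\widetilde{s}$ is additive and $|\widetilde{\varepsilon}| \leq 1$. So $2\widetilde{s}(K)$ is the limit of $s^\#(\#^m K)/m$. The corresponding limit for $\nu^\#$ is the definition of $2\tau^\#(K)$, and $\varepsilon^\#$ is defined to be $2\tau^\# - \nu^\#$. The other two equalities follow.
\end{proof}

\section{Instanton Homology} \label{sec:instantons}

We work in the framework of \cite[\S\S 2--4]{kmknot}, with local coefficients as in \cite[\S 3.9]{yaft} and \cite{bhat}.

\subsection{Maps from Cobordisms and Orientations} \label{sec:orientations}

Consider a closed connected oriented 3-manifold with a link and a \emph{bundle set}, that is, a 1-manifold dual to $w_2$ whose boundary lies on the link. Suppose that there is a non-integral surface in the sense of \cite[Definition 3.1]{kmknot}. These data define a finitely generated free complex with a relative $\Z/4$ grading, of which we retain only the parity. For $I^\#$, one adds a Hopf link in a small ball, and adds an arc joining its components to the bundle set.

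A cobordism $(W,S,w)$ has a singular surface $S$ and a bundle set $w$. Together with an $I$-orientation, which is one of the two orientations of a determinant line, it induces a chain map. This is functorial up to chain homotopy, which we denote by $\simeq$. Changing $w$ by a mod 2 boundary in the interior of $W$ changes the map at most by a sign.

We shall need the excision property of determinant lines \cite{don}, \cite[\S 7.1]{dk} in the following form. Suppose that two cobordisms have the same ends, and that both contain $[0,1] \times M$ with product data, where $M$ is a 3-manifold with torus boundary. There are two bijections between their sets of $I$-orientations. Excision identifies this pair of bijections for different choices of $M$. The identification respects composition, isomorphisms which are the identity on $[0,1] \times M$, and the grafting of a fixed connection outside $[0,1] \times M$. So the sign comparing two bijections built from these operations is independent of $M$.

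The next lemma is the usual connected sum argument for $\CPbar$; see \cite{dk}, \cite[\S 5]{sca} and \cite[\S 4]{ly}.

\begin{lemma} \label{lem:ordinary}
Blow up $(W,S,w)$ at a point away from $S \cup w$, and let $E$ be the exceptional sphere. With bundle set $w$, the induced map is unchanged up to sign and homotopy. With bundle set $w \cup E$, it is null-homotopic. \qed
\end{lemma}

\subsection{Local Coefficients} \label{sec:local}

Our links have a distinguished framed component $K$, disjoint from the bundle set. We allow holonomy variables on the other components, as in \cite[Theorem 5.1]{bhat}, and write $R_0$ for the ring of integral Laurent polynomials in them. For $I^\#$ we have $R_0 = \Z$. Put $\Lambda = R_0[T^{\pm1}]$, where $T$ is the variable for the holonomy along $K$ in the maximal torus of $SU(2)$.

Let $\Sigma$ be the component of the singular surface which meets $K$. It will always be a disc or an annulus, transverse to the bundle set. Along $\Sigma$, the adjoint bundle of an orbifold connection $A$ is the sum of a line and an oriented plane bundle. Let $c_1(A)$ be the Chern form of the plane bundle, and put
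\[
l(A) = -\frac12 \int_\Sigma c_1(A).
\]
This is the monopole number, up to a constant independent of $A$. (The opposite sign convention only replaces $T$ by $T^{-1}$.)

Counting solutions with weight $T^{l(A)}$ gives the \emph{raw} map of the cobordism, which we mark with a bar. It has the form $T^c m$, where $m$ is a chain map over $\Lambda$ and the class of $c$ in $\R/\Z$ is determined by the cobordism and its bundle. At an end which does not meet $\Sigma$, the complex is tensored with $\Lambda$. We call $m$ a \emph{normalisation}; it is unique up to an integer power of $T$. Since $l$ is additive, raw maps are functorial and the constants $c$ add under composition.

\subsection{Fillings and Elementary Cobordisms} \label{sec:fillings}

An \emph{exterior} is a compact connected oriented 3-manifold $M$ with torus boundary, together with a meridian and longitude $\mu, \lambda \subset \partial M$ and with a link, a bundle set $\omega$ and a non-integral surface in its interior. For $s \in \Z \cup \{\infty\}$, let $Y_s$ be the filling of slope $s$ and let $K_s$ be the core of the filling torus. Put $(Y,K) = (Y_\infty, K_\infty)$.

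Let $C_s^\ep$ be the complex over $R_0$ of $Y_s$, with the link in $M$ and the bundle set $\omega \cup \ep K_s$. Let $D$ be the complex over $\Lambda$ of $Y$, with $K$ added to the link and the bundle set $\omega$. When $\ep$ occurs in an exponent of $T$, we represent it by $0$ or $1$.

If $(s,s')$ is one of $(\infty,n)$, $(n,n+1)$ or $(n,\infty)$, there is a 2-handle cobordism
\[
W_{s,s'} = ([0,1] \times M) \cup B^4 : Y_s \to Y_{s'} .
\]
The knots $K_s$ and $K_{s'}$ form a Hopf link in $\partial B^4$, and bound the core and the co-core. The data on $[0,1] \times M$ are always the product data. Adding $\ep$ times the core and $\ep'$ times the co-core to the bundle set gives a map $C_s^\ep \to C_{s'}^{\ep'}$. Since $H_2(B^4;\Z/2)=0$, any other extension of the bundle set over $B^4$ gives the same map up to sign. In this way we obtain
\[
x : C_n^\ep \to C_{n+1}^\ep, \qquad y : C_n^\ep \to C_{n+1}^{\ep+1}, \qquad f^e : C_n^\ep \to C_\infty^e .
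\]
There are also two singular maps
\[
\phi_n^\ep : C_n^\ep \to D, \qquad \xi_n^\ep : D \to C_n^\ep \otimes \Lambda .
\]
The first comes from $W_{n,\infty}$, with the co-core singular and $\ep$ times the core in the bundle set. The second comes from $W_{\infty,n}$, with the roles of core and co-core exchanged. We drop indices when they are clear, and also write $\phi$ for its $\Lambda$-linear extension.

\subsection{The Triangles of Floer and Bhat}

\begin{theorem}[{Floer \cite{flo}, Scaduto \cite[\S\S 2, 5, 6]{sca}}] \label{thm:floer}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\ep + \ep' + e$ is odd, the maps $C_n^\ep \to C_{n+1}^{\ep'} \to C_\infty^e \to C_n^\ep$ induce an exact triangle on homology. The second map extends to a homotopy equivalence from the cone of the first.
\item Let $\gamma_1 \cup \gamma_2$ be a framed link in a closed 3-manifold, disjoint from the singular link, the bundle set and a non-integral surface. Let $e_1, e_2 \in \Z/2$. Attach a $(-1)$-framed 2-handle along each $\gamma_m$, adding $e_m$ times its co-core to the bundle set. The two orders of attachment give a square of chain maps, which commutes up to a homotopy when the two composite $I$-orientations agree. This homotopy can be chosen so that the total complex computes the homology of $(0,0)$-surgery on $\gamma_1 \cup \gamma_2$, with $e_m+1$ times the $m$th surgery core added to the bundle set. \qed
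\end{enumerate}
\end{theorem}

Part (ii) is the link surgeries theorem for two components. The theorem is usually stated with exactly one of $\ep,\ep',e$ non-zero; adding $\mu$ to $\omega$ gives the remaining case.

\begin{remark}
There is no singular link in \cite{sca}, but the proof applies unchanged when one is present away from the surgery. The pieces split off by the families of metrics lie in the part of the cobordism built from the surgery tori, and so miss the singular surface. Of the complementary piece, the proof needs only that solutions are irreducible and can be made regular, and that parametrised moduli spaces of dimension at most one do not bubble. These facts are provided by \cite[\S 3]{kmknot}. The weights of the local system are constant on components of the moduli spaces and multiplicative under gluing, so each identity holds with weights.
\end{remark}

\begin{theorem}[{Bhat \cite[Theorem 5.1]{bhat}}] \label{thm:bhat}
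For all $n$ and $\ep$, the derived category of $\Lambda$ contains an exact triangle
\[
C_n^\ep \otimes \Lambda \longrightarrow C_{n+2}^\ep \otimes \Lambda \xrightarrow{\ \phi\ } D \xrightarrow{\ \xi\ } C_n^\ep \otimes \Lambda .
\]
\end{theorem}

The cited statement is the case $\ep=0$, with any framing and any $\omega$. For $\ep = 1$, apply it to $\omega \cup \mu$. The curve $\mu$ is parallel to the core in each integer filling, and in $Y$ it bounds a disc meeting $K$ once. The annuli and the disc give invertible cobordisms which identify the three complexes with ours. They identify the maps up to units because $H_2(B^4;\Z/2) = 0$.

\section{Preliminaries for the Proof} \label{sec:prelim}

We can now state the result in full. All complexes are $\Z/2$-graded, and we suppress grading shifts. We call a sequence $C \to C' \to C''$ \emph{distinguished} if the second map extends to a homotopy equivalence from the cone of the first. Such a sequence gives an exact triangle on homology after any change of coefficients.

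\begin{theorem} \label{thm:main}
Let $M$ be an exterior. The signs and normalisations of $x$, $y$ and $\phi$ can be chosen so that $xy \simeq yx$, $\phi x \simeq \phi$ and $T\phi y^2 \simeq \phi$, and so that the following hold for all $n$ and $\ep$.
\begin{enumerate}[label=(\roman*)]
\item Let $R$ be a commutative $R_0$-algebra, and let $p,i,j,d,\psi$ be as in Theorem~\ref{thm:intro}. Then
\[
C_n^\ep \otimes R \xrightarrow{\ \psi\ } C_{n+d}^{\ep+j} \otimes R \longrightarrow \big(D \otimes_\Lambda R[T]/(p)\big) \oplus (C^1_\infty \otimes R)^{\oplus i} \oplus (C^0_\infty \otimes R)^{\oplus j}
\]
is distinguished, where the second map has components $\phi$, $f^1$ and $f^0$.
\item For every commutative $R_0$-algebra $R$, the maps $T^m \phi^\ep_{n+4m}$ induce an isomorphism
\[
\varinjlim_m H(C^\ep_{n+4m} \otimes R) \cong H(D \otimes_{R_0} R),
\]
where the limit is taken along $x^2y^2$.
\item For every $k \in \Z$, the complex $C^\ep_{n+2k}$ is homotopy equivalent to the cone of $x^2 - Ty^2 : C^\ep_{n-2} \otimes V_{k-1} \to C^\ep_n \otimes V_k$.
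\end{enumerate}
\end{theorem}

Theorems~\ref{thm:intro}, \ref{thm:limit} and \ref{thm:formula} are the case in which the link in $M$ is the auxiliary Hopf link.

\subsection{Composites of Elementary Cobordisms}

Let $(W,S,w)$ be a cobordism with distinguished component $\Sigma \subset S$, and let $e \in \{0,1\}$. Blow up a point of $\Sigma \setminus w$, replace $\Sigma$ by its proper transform, and add $e$ times the exceptional sphere $E$ to $w$. We call the result the \emph{blow-up of type $e$}.

\begin{lemma} \label{lem:topology}
The cobordisms defining $\phi_{n+1} x$ and $\phi_{n+1} y$ on $C^\ep_n$ are the blow-ups of types $0$ and $1$, respectively, of the cobordism defining $\phi^\ep_n$. The cobordisms defining $x \xi^\ep_n$ and $y \xi^\ep_n$ are the blow-ups of types $0$ and $1$ of those defining $\xi^\ep_{n+1}$ and $\xi^{\ep+1}_{n+1}$, respectively. The identifications are the identity on $[0,1] \times M$ and do not depend on $M$.
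\end{lemma}

\begin{proof}
In each case we compose two consecutive cobordisms $W_{s,s'}$ and $W_{s',s''}$ from Floer's triangle. The co-core of the first and the core of the second form a sphere $E$ of square $-1$. The union of the two 4-balls is a disc bundle over $E$, in which the core of the first cobordism and the co-core of the second are fibres. Blowing down $E$ gives $W_{s,s''}$, and takes these fibres to its core and co-core. One of the fibres is the singular disc.

Suppose that the non-singular factor maps $C_n^\ep$ to $C_{n+1}^{\ep'}$. For $\phi$, the bundle set in the disc bundle is $\ep F + \ep' E$, where $F$ is the other fibre. Push the core of $W_{s,s''}$ off the blown-up point, keeping its boundary fixed, to get a disc $F'$. Then $F$ is homologous to $F' + E$ mod 2, so the bundle set is homologous to $\ep F' + (\ep+\ep')E$. For $\xi$, the bundle set is $\ep E + \ep' F$, which in the same way is homologous to $\ep' F' + (\ep+\ep')E$. In both cases the type is $\ep+\ep'$.
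\end{proof}

\section{A Moduli Space Computation} \label{sec:moduli}

This section proves the following blow-up formula.

\begin{proposition} \label{prop:blowup}
Let $\widehat{W}_e$ be the blow-up of type $e$ of a cobordism $W$. An $I$-orientation of $W$ determines one of $\widehat{W}_e$, by grafting a fixed connection, and with these the raw maps satisfy
\[
\overline{m}(\widehat{W}_0) \simeq T^{1/4}\, \overline{m}(W), \qquad \overline{m}(\widehat{W}_1) \simeq T^{-1/4}\, \overline{m}(W).
\]
The grafting preserves the index and adds $(-1)^e/4$ to $l$.
\end{proposition}

The blow-up is the connected sum of pairs with $(Z,\Sigma_0)$, where $Z = \CPbar$ and $\Sigma_0$ is a line. With cone angle $\pi$ along $\Sigma_0$, the orbifold $Z$ is the weighted projective plane $\PP(1,2,2)$ with reversed orientation. It has an orbifold metric with $W^+=0$ and positive scalar curvature \cite{gl}; see also \cite{al}. We use this metric.

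\begin{lemma} \label{lem:model}
Consider singular ASD connections on $(Z,\Sigma_0)$ with $w_2$ dual to $eE$ and with arbitrary instanton and monopole numbers. All of them have index at least $-1$. Up to gauge there is exactly one, $B_e$, of index $-1$. It has stabiliser $U(1)$, its groups $H^1$ and $H^2$ vanish, and $l(B_e) = (-1)^e/4$.
\end{lemma}

\begin{proof}
By the index formula \cite[Lemma 2.11]{kmknot}, a connection of energy $\kappa$ has index
\[
8\kappa - \tfrac32\big(\chi(Z) + \sigma(Z)\big) + \chi(\Sigma_0) + \tfrac12 \Sigma_0 \cdot \Sigma_0 = 8\kappa - \tfrac32 .
\]
The adjoint bundle of a reducible connection is $\R \oplus N$, where the Chern form of $N$ represents $(m+\frac12) \mathrm{PD}[\Sigma_0]$ for an integer $m \equiv e \pmod 2$. Since $b^+(Z)=0$ and $Z \setminus \Sigma_0$ is simply connected, Hodge theory gives exactly one reducible ASD connection for each such $m$. It has
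\[
\kappa = \tfrac14 \big(m+\tfrac12\big)^2, \qquad \ind = 2m(m+1) - 1, \qquad l = \tfrac12\big(m+\tfrac12\big).
\]
The index is $-1$ exactly when $m = -e$. This defines $B_e$, which has $\kappa = 1/16$ and $l = (-1)^e/4$.

Adding instantons and monopoles changes $\kappa$ by multiples of $1/2$. So every ASD connection has $\kappa \geq 1/16$, and hence index at least $-1$. By the Weitzenb\"ock argument of \cite{ahs}, every ASD connection for our metric has $H^2=0$, so its index is $h^1 - h^0$. Also $h^0 \leq 1$, because the stabiliser commutes with the holonomy around $\Sigma_0$. Index $-1$ therefore forces $h^0=1$ and $h^1=0$, and the connection is $B_e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
Choose regular perturbations on $W$, supported away from the point of connected sum, and shrink the neck. Its cross-section is $S^3$ with an unknot. This pair has a single flat connection, with $h^0=1$ and $h^1=0$.

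Take a sequence of index zero solutions on $\widehat{W}_e$ as the neck shrinks. A subsequence converges weakly to a solution $A$ on $W$, a solution $B$ on $Z$, and possibly some trajectories on the ends. Let $\kappa' \geq 0$ be the energy lost in bubbles and in the neck. Then
\[
0 = \ind A + \ind B + 1 + 8\kappa' + (\text{sum of the indices of the trajectories}).
\]
The solution $A$ is irreducible and regular, so $\ind A \geq 0$. Each non-constant trajectory has positive index. By Lemma~\ref{lem:model}, we must have $\ind A = 0$, $B = B_e$ and $\kappa'=0$, with no trajectories.

Conversely, $A$ and $B_e$ are unobstructed, so the gluing theorem \cite[\S 7.2]{dk} applies, equivariantly in the orbifold chart. The circle of gluing parameters is a single orbit of the stabiliser of $B_e$. For a small neck, gluing is therefore a bijection between the zero-dimensional moduli spaces of $W$ and $\widehat{W}_e$, and it adds $l(B_e)$ to $l$.

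Finally, the group $H^0$ of $B_e$ restricts isomorphically to that of the neck, and its other cohomology groups vanish. So grafting $B_e$ identifies the determinant lines over the configuration spaces of $W$ and $\widehat{W}_e$. This is compatible with adding instantons and monopoles away from the neck. It defines the $I$-orientation of $\widehat{W}_e$, and with this choice the bijection preserves signs.
\end{proof}

\section{Proof of the Triangles} \label{sec:proof}

We start with an algebraic construction which produces all the triangles, but with an abstract complex in place of $D$. We then check that it applies to the surgery complexes, and finally identify the abstract complex with $D$.

\subsection{A Koszul Construction} \label{sec:algebra}

In this subsection $R$ is a commutative noetherian ring of finite global dimension. An acyclic complex of free $R$-modules then has projective cycles, and so is contractible. Hence quasi-isomorphisms of free complexes are homotopy equivalences, and morphisms between free complexes in the derived category are homotopy classes of chain maps. The same holds over $R[T^{\pm1}]$.

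Let $G = \Z \oplus \Z/2$, and let $C = \bigoplus_{g \in G} C_g$ be a sum of finitely generated free complexes. Suppose that $x$ and $y$ are even chain maps of degrees $(1,0)$ and $(1,1)$, and that $h$ is an odd map of degree $(2,1)$ with $\partial h + h \partial = xy - yx$. Let $\Kos(x,y,h)$ be $C^{\oplus 4}$ with the differential
\[
(a,b_1,b_2,c) \mapsto (\partial a,\ ya - \partial b_1,\ -xa - \partial b_2,\ -ha + xb_1 + yb_2 + \partial c).
\]
It is the direct sum over $G$ of the total complexes of the squares formed by $x$ and $y$.

\begin{definition}
We call $(C,x,y,h)$ a \emph{Koszul system} if $\Kos(x,y,h)$ is acyclic.
\end{definition}

Since $\Kos(x,y,h)$ is then contractible, the condition survives a change of rings. Fix a Koszul system. Let $\cA = R[u,v]$, where $u$ and $v$ have the degrees of $x$ and $y$. Applying the construction above to $C \otimes_R \cA$, define
\[
\widetilde{C} = \Kos(x-u,\, y-v,\, h).
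\]
After shifting the first three summands, this is a $G$-graded complex of free $\cA$-modules. Let $\iota : C \to \widetilde{C}$ be the inclusion $c \mapsto (0,0,0,c \otimes 1)$. For a graded $\cA$-module $N$, put $\cC(N) = \widetilde{C} \otimes_\cA N$.

\begin{lemma} \label{lem:strict}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The map $\iota$ is a homotopy equivalence over $R$, and $\iota x \simeq u \iota$ and $\iota y \simeq v \iota$.
\item Let $0 \to N_1 \to N_2 \to N_3 \to 0$ be a complex of graded $\cA$-modules, free over $R$ in each degree. Suppose it becomes exact after inverting $u$, and also after inverting $v$. Then $\cC(N_1) \to \cC(N_2) \to \cC(N_3)$ is distinguished.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Filter $\widetilde{C}$ by the polynomial degree in $u$ and $v$, increased by $2,1,1,0$ on the four summands. The filtration is exhaustive and its lowest term is $\iota(C)$. The terms $x$, $y$ and $h$ of the differential lower the filtration. So the associated graded complex is the tensor product of $C$ with the Koszul complex of $(u,v)$, whose pieces of positive degree are contractible. Thus $\iota$ is a quasi-isomorphism. The two homotopies are the inclusions of $C$ in the second and third summands.

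(b) The functor $\cC$ is exact and commutes with direct limits. If $u$ and $v$ act as zero on $N$, then $\cC(N) = \Kos(x,y,h) \otimes_R N$ is acyclic. By taking extensions and direct limits, $\cC(N)$ is acyclic whenever each element of $N$ is killed by a power of the ideal $(u,v)$. The three homology modules of the given complex have this property. Hence $\Cone(\cC(N_1) \to \cC(N_2)) \to \cC(N_3)$ is a quasi-isomorphism.
\end{proof}

Each graded piece of $\cA_{uv} = \cA[u^{-1},v^{-1}]$ is free of rank one over $R[T^{\pm1}]$, where $T = u^2/v^2$. So $\widetilde{D}_g = \cC(\cA_{uv})_g$ is a free complex over $R[T^{\pm1}]$. By Lemma~\ref{lem:strict}(a), its homology is
\begin{equation} \label{eqn:L}
\cL_g = H(C)[x^{-1},y^{-1}]_g = \varinjlim_m H(C_{g+(4m,0)}),
\end{equation}
where the limit is along $x^2y^2$ and $T$ acts as $x^2/y^2$. We also write $\iota$ for the maps from $C_g$ to $\widetilde{D}_g$ and to the quotients below.

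\begin{proposition} \label{prop:algebra}
For a Koszul system the following hold.
\begin{enumerate}[label=(\alph*)]
\item With $p,i,j,d,\psi$ as in Theorem~\ref{thm:intro}, there is a distinguished sequence
\[
C_{g-(d,j)} \xrightarrow{\ \psi\ } C_g \xrightarrow{\ \iota\ } \widetilde{D}_g/p\widetilde{D}_g \oplus \cC(\cA/u)_g^{\oplus i} \oplus \cC(\cA/v)_g^{\oplus j}.
\]
\item There is a distinguished sequence over $R[T^{\pm1}]$
\[
C_{g-(2,0)}[T^{\pm1}] \xrightarrow{x^2 - Ty^2} C_g[T^{\pm1}] \xrightarrow{\ \iota\ } \widetilde{D}_g .
\]
In particular, $\cL_g$ is finitely generated over $R[T^{\pm1}]$.
\item For $k \in \Z$, the complex $C_{g+(2k,0)}$ is homotopy equivalent to the cone of $x^2 - Ty^2 : C_{g-(2,0)} \otimes V_{k-1} \to C_g \otimes V_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $P = v^{2k} p(u^2/v^2)$ and consider
\[
0 \to \cA \xrightarrow{u^i v^j P} \cA \to \cA_{uv}/(P) \oplus \cA/(u^i) \oplus \cA/(v^j) \to 0 .
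\]
The first map is injective because $p_k$ is a unit. After inverting $u$, the elements $P$ and $v$ generate the unit ideal, since $P \equiv p_k u^{2k} \pmod v$. In particular $v$ is invertible modulo $P$, and the sequence is exact by the Chinese remainder theorem. The same holds after inverting $v$, because $p_0$ is a unit. Now apply Lemma~\ref{lem:strict}.

(b) Apply (a) over $R[\tau^{\pm1}]$, with $p = T - \tau$ and $i=j=0$. The third term is $\widetilde{D}_g$, with $\tau$ acting as $T$.

(c) For $k \geq 0$, consider the complex
\[
0 \to \cA \otimes V_{k-1} \xrightarrow{u^2 - Tv^2} \cA \otimes V_k \to \cA \to 0, \qquad T^m \mapsto u^{2m} v^{2k-2m}.
\]
For $k<0$, consider
\[
0 \to \cA \to \cA \otimes V_{k-1} \xrightarrow{u^2 - Tv^2} \cA \otimes V_k \to 0, \qquad 1 \mapsto \sum_{m=k}^{-1} u^{-2m-2} v^{2m-2k} T^m .
\]
The matrix of $u^2 - Tv^2$ has two non-zero diagonals, with entries $u^2$ and $-v^2$. Gaussian elimination shows that each complex is exact once $u$ or $v$ is inverted. Lemma~\ref{lem:strict} applies again.
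\end{proof}

\subsection{The Chain Maps and their Signs} \label{sec:signs}

Return to an exterior $M$, and put $C_{(n,\ep)} = C_n^\ep$. Choose an $I$-orientation for each cobordism defining a map $\phi_n^\ep$. Orient the cobordisms defining $x$ and $y$ so that the identifications in the first sentence of Lemma~\ref{lem:topology} preserve $I$-orientations. Proposition~\ref{prop:blowup} gives
\[
\overline{\phi}\, x \simeq T^{1/4}\, \overline{\phi}, \qquad \overline{\phi}\, y \simeq T^{-1/4}\, \overline{\phi}, \qquad x\, \overline{\xi} \simeq \pm T^{1/4}\, \overline{\xi}, \qquad y\, \overline{\xi} \simeq \pm T^{-1/4}\, \overline{\xi}.
\]
Fix a $\Z/2$ grading on $D$, and grade each $C_n^\ep$ so that $\phi$ is even. Grafting preserves the index, so $x$ and $y$ are even.

Let $c$ be the constant of Section~\ref{sec:local} for $\overline{\phi}{}^0_0$. By the last sentence of Proposition~\ref{prop:blowup}, the constant for $\overline{\phi}{}^\ep_n$ is $c + n/4 - \ep/2$ modulo $\Z$. We may therefore normalise by
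\begin{equation} \label{eqn:normalise}
\phi_n^\ep = T^{-c - n/4 + \ep/2}\, \overline{\phi}{}^\ep_n .
\end{equation}

\begin{lemma} \label{lem:relations}
On $C_n^\ep$ we have $\phi x \simeq \phi$ and $\phi y \simeq T^{-\ep} \phi$. Consequently $T \phi y^2 \simeq \phi$. The maps $\xi$ can be normalised so that
\begin{equation} \label{eqn:xi}
\xi^\ep_{n+2} \simeq \pm x^2 \xi^\ep_n \simeq \pm T y^2 \xi^\ep_n .
\end{equation}
Suppose that an exterior $M'$ is obtained from $M$ by surgery on a framed knot in its interior, and let $z$ denote the maps induced by the 2-handle on the complexes $C_s^\ep$ and $D$. Then $z$ commutes with $x$, $y$ and $f^e$ up to sign and homotopy. There is one normalisation of $z$ on $D$ for which $z \phi_n^\ep \simeq \pm \phi_n^\ep z$ for all $n$ and $\ep$.
\end{lemma}

\begin{proof}
The relations for $\phi$ and $\xi$ restate those for the raw maps. Handles attached along disjoint knots can be attached in either order. This gives the commutation with $x$, $y$ and $f^e$, and also $\overline{z}\, \overline{\phi} \simeq \pm \overline{\phi}\, z$. If $c'$ is the constant for $M'$, then \eqref{eqn:normalise} shows that $T^{c-c'} \overline{z}$ is the required normalisation.
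\end{proof}

We shall use the following observation several times. If a 3-manifold contains a 2-sphere which misses the link and meets the bundle set in an odd number of points, then it has no flat connections, and its complex is acyclic.

\begin{proposition} \label{prop:koszul}
There is a homotopy $h$ which makes $(C,x,y,h)$ a Koszul system over $R_0$.
\end{proposition}

\begin{proof}
Fix $n$ and $\ep$. Inside the filling torus of $Y_n$, take a torus parallel to $\partial M$. Let $\gamma_1$ and $\gamma_2$ be parallel copies of $\mu$ on it, framed by the torus. Apply Theorem~\ref{thm:floer}(ii) with $e_1=0$ and $e_2=1$.

In the $(0,0)$-surgery, the annulus between $\gamma_1$ and $\gamma_2$ closes up to a sphere. This sphere meets each surgery core once, and exactly one of the cores lies in the bundle set. It misses the rest of the bundle set and the link. So the total complex of the square is acyclic.

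Each $(-1)$-surgery leaves the filling a solid torus and raises its slope by one. The surgery core generates the first homology of the new solid torus. So the vertices of the square are $C_n^\ep$, $C_{n+1}^\ep$, $C_{n+1}^{\ep+1}$ and $C_{n+2}^{\ep+1}$. By Section~\ref{sec:fillings}, the edges for $\gamma_1$ are $\pm x$ and those for $\gamma_2$ are $\pm y$. Let $\eta = \pm 1$ compare our $I$-orientations for $xy$ and $yx$ under the interchange of the two handles, so that $xy \simeq \eta\, yx$. It remains to show that $\eta=1$.

By construction, our $I$-orientations for $xy$ and $yx$ correspond under a second bijection: compose with the cobordism defining $\phi_{n+2}$, and blow down twice to reach the one defining $\phi_n$. The sign $\eta$ compares the two bijections. By Section~\ref{sec:orientations} it does not depend on $M$, and we may compute it in an example.

Let $M$ be a solid torus in which the slope $n-2$ bounds a disc. Put the auxiliary Hopf link in a ball in $M$, and add $\ep+1$ times the core of $M$ to the bundle set. Then $C_{n-2}^\ep$ is acyclic, so $\phi : H(C_n^\ep) \otimes \Lambda \to H(D)$ is an isomorphism by Theorem~\ref{thm:bhat}. Here $K$ is the unknot in $S^3$, so $H(D) \cong \Lambda^2$ and $2\phi \neq 0$ on $H(C_n^\ep)$. By Lemma~\ref{lem:relations}, both $\phi xy$ and $\phi yx$ equal $T^{-\ep}\phi$ on this group. Hence $\eta=1$.
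\end{proof}

Theorem~\ref{thm:main}(iii) now follows from Proposition~\ref{prop:algebra}(c).

\subsection{The Direct Limit}

By Lemma~\ref{lem:relations}, the maps $T^m \phi$ on the terms of \eqref{eqn:L} define a $\Lambda$-linear map
\[
\Phi_g : \cL_g \to H(D).
\]
The maps $x$ and $y$ identify the modules $\cL_g$ with one another, and identify the maps $\Phi_g$ up to powers of $T$. So injectivity or surjectivity for one $g$ implies it for all, and we omit the subscript.

\begin{lemma} \label{lem:onto}
The map $\Phi$ is surjective for every exterior.
\end{lemma}

\begin{proof}
Let $b \in H(D)$. The element $\xi^\ep_n(b)$ is a Laurent polynomial in $T$ with coefficients in $H(C_n^\ep)$. Suppose its exponents lie in an interval $[m_0,m_1]$. By \eqref{eqn:xi},
\[
\xi^\ep_{n+2N}(b) = \pm x^{2N} \xi^\ep_n(b) = \pm T^N y^{2N} \xi^\ep_n(b).
\]
The exponents of this element lie both in $[m_0,m_1]$ and in $[m_0+N,m_1+N]$. It therefore vanishes for $N > m_1-m_0$. By Theorem~\ref{thm:bhat}, $b$ then lies in the $\Lambda$-span of the image of $\phi^\ep_{n+2N+2}$, and so in the image of $\Phi$.
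\end{proof}

\begin{lemma} \label{lem:base}
If some $C_n^\ep$ is acyclic, then $\Phi$ is injective.
\end{lemma}

\begin{proof}
The map $\iota : H(C_{n+2}^\ep) \otimes \Lambda \to \cL_{(n+2,\ep)}$ is an isomorphism by Proposition~\ref{prop:algebra}(b). The composite $\Phi \iota = \phi$ is an isomorphism by Theorem~\ref{thm:bhat}.
\end{proof}

We reduce the general case to this one by a surgery inside the exterior.

\begin{proposition} \label{prop:iso}
The map $\Phi$ is an isomorphism for every exterior.
\end{proposition}

\begin{proof}
Let $a \in H(C_n^\ep(M))$ satisfy $\phi(a)=0$. We must show that $a$ is killed by a power of $xy$.

Let $\gamma$ be a curve of slope $n$ on a torus in $M$ which is parallel and close to $\partial M$, framed by that torus. Let $M'$ be the result of $(-1)$-surgery on $\gamma$, with $\ep+1$ times the surgery core added to the bundle set. Let $M''$ be the result of $0$-surgery, with $\ep$ times the core added. Theorem~\ref{thm:floer}(i), applied to $\gamma$, gives exact triangles of the form
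\[
M'' \xrightarrow{\ \alpha\ } M \xrightarrow{\ z\ } M' \xrightarrow{\ \beta\ } M''
\]
for each of the groups $H(C_g)$ and for $H(D)$. We normalise the maps as in Lemma~\ref{lem:relations}.

We make two observations. First, $\gamma$ bounds a disc in $Y_n$ which induces its framing and meets $K_n$ once. So for this filling the cobordism defining $z$ is a blown-up cylinder. The exceptional sphere misses the singular surface, and meets the bundle set in $\ep + (\ep+1)$ points mod 2. By Lemma~\ref{lem:ordinary}, $z(a)=0$.

Second, the slope $n$ bounds a disc in $M''$ which misses the link and meets the bundle set in $\ep$ points mod 2. So $C_n^{\ep+1}(M'')$ is acyclic, and $\Phi$ is injective for $M''$ by Lemma~\ref{lem:base}.

By the first observation, $a = \alpha(a'')$ for some $a'' \in H(C_n^\ep(M''))$. Then $\alpha\phi(a'') = \pm\phi(a) = 0$, so $\phi(a'') = \beta(b)$ for some $b \in H(D(M'))$. By Lemma~\ref{lem:onto} for $M'$, we can write $b = T^m \phi(a')$ with $m \geq 0$ and $a' \in H(C^\ep_{n+4m}(M'))$. For the appropriate sign,
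\[
\phi\big( (xy)^{2m} a'' \mp \beta(a') \big) = T^{-m}\phi(a'') - T^{-m}\beta(b) = 0 .
\]
By the second observation, $(xy)^{2m} a'' \mp \beta(a')$ is killed by some power $(xy)^N$. Apply $\alpha$, which commutes with $x$ and $y$ up to sign and satisfies $\alpha\beta=0$. We obtain $(xy)^{N+2m} a = 0$.
\end{proof}

\subsection{Identifying the Third Term}

\begin{proposition} \label{prop:compare}
For each $g \in G$ there is a homotopy equivalence $\Theta : \widetilde{D}_g \to D$ over $\Lambda$ such that $\Theta \iota \simeq \phi$ on $C_g$.
\end{proposition}

\begin{proof}
The module $\cL_g$ is finitely generated over $\Lambda$. So for large $m$ and $g' = g+(4m,0)$, the map $\iota : H(C_{g'}) \otimes \Lambda \to \cL_{g'}$ is surjective.

By Lemma~\ref{lem:relations}, $\phi \circ (x^2 - Ty^2) \simeq 0$. Proposition~\ref{prop:algebra}(b) therefore gives a chain map $\Theta' : \widetilde{D}_{g'} \to D$ over $\Lambda$ with $\Theta' \iota \simeq \phi$. On homology, $\Theta'$ agrees with $\Phi$ on the image of $\iota$, and so everywhere. It is a homotopy equivalence by Proposition~\ref{prop:iso}.

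Put $\Theta = T^m \Theta' \circ (uv)^{2m}$. Multiplication by $uv$ is invertible, and
\[
\Theta \iota \simeq T^m \Theta' \iota (xy)^{2m} \simeq T^m \phi (xy)^{2m} \simeq \phi . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The relations are Lemma~\ref{lem:relations} and Proposition~\ref{prop:koszul}, and (iii) has been proved.

For (i), distinguished sequences survive a change of rings. So it is enough to treat the universal case, in which the $p_m$ are indeterminates and $R$ is obtained from $R_0[p_0,\dots,p_k]$ by inverting $p_0$ and $p_k$. This ring is noetherian of finite global dimension, so Proposition~\ref{prop:algebra}(a) applies with $g = (n+d,\ep+j)$.

Proposition~\ref{prop:compare} identifies the first summand of its third term with $D \otimes_\Lambda R[T]/(p)$, taking $\iota$ to $\phi$. By the case $p=1$, $i=1$, $j=0$ of Proposition~\ref{prop:algebra}(a), the complex $\cC(\cA/u)_g$ is equivalent to the cone of $x$, compatibly with the maps from $C_g$. Theorem~\ref{thm:floer}(i) then identifies it with $C^1_\infty \otimes R$, taking $\iota$ to $f^1$. In the same way $\cC(\cA/v)_g \simeq C^0_\infty \otimes R$, with $\iota$ going to $f^0$. This proves (i).

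For (ii), the case $R=R_0$ is Proposition~\ref{prop:iso}. Let $C^{\mathrm{tel}}$ be the mapping telescope of the complexes $C^\ep_{n+4m}$ along $x^2y^2$. The maps $T^m\phi$ and the homotopies between them define a chain map $C^{\mathrm{tel}} \to D$ which induces $\Phi$. It is a quasi-isomorphism of free $R_0$-complexes, hence a homotopy equivalence, and it remains one after tensoring with $R$.
\end{proof}

\subsection{The Third Map at Distance Two}

We finish by showing that Bhat's map $\xi$ can serve as the connecting homomorphism. This result was not used in Section~\ref{sec:applns}.

\begin{proposition} \label{prop:third}
For every commutative noetherian $\Lambda$-algebra $R$, the following is an exact triangle:
\begin{equation*}
\begin{tikzcd}[column sep=small]
H(C_n^\ep \otimes R) \arrow[rr, "x^2 - Ty^2"] & & H(C_{n+2}^\ep \otimes R) \arrow[dl, "\phi"] \\
& H(D \otimes_\Lambda R) \arrow[ul, "\xi"] &
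\end{tikzcd}
\end{equation*}
\end{proposition}

\begin{proof}
Propositions~\ref{prop:algebra}(b) and \ref{prop:compare} give such a triangle with a connecting map $\delta$, defined over $\Lambda$, in place of $\xi$. This triangle and that of Theorem~\ref{thm:bhat} share the map $\phi$. So $\xi \simeq \theta\delta$ for a self-equivalence $\theta$ of $C_n^\ep \otimes \Lambda$. On homology with coefficients in $R$, it follows that
\[
\ker \xi = \im \phi, \qquad \im \xi = \theta(N), \qquad \text{where } N = \ker(x^2 - Ty^2).
\]

By \eqref{eqn:xi}, $x^2 \xi \simeq \eta'\, T y^2 \xi$ for a sign $\eta'$. This sign compares two bijections between the $I$-orientations for $x^2$ and for $y^2$. They are obtained by composing with the cobordism for $\phi$ or for $\xi$ and then blowing down twice. By Section~\ref{sec:orientations}, $\eta'$ does not depend on $M$.

To compute it, take the right-handed trefoil, which has $r_0=1$ \cite{bs}. By Theorem~\ref{thm:concordance}(i), its homology over $\C[T^{\pm1}]$ has torsion at exactly one point $T=\tau_0 \in \C^\times$. So the function $e(\tau) = \dim_\C \ker(x^2 - \tau y^2)$ on $\C^\times$ has a strict maximum at $\tau_0$. At $T=\tau_0$, the image of $\xi$ has dimension $e(\tau_0)$ and lies in the kernel of $x^2 - \eta'\tau_0 y^2$. Hence $e(\eta'\tau_0) \geq e(\tau_0)$, which forces $\eta'=1$.

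For any exterior we therefore have $\theta(N) \subset N$. The ascending chain $N \subset \theta^{-1}N \subset \theta^{-2}N \subset \cdots$ lies in a noetherian module and so stabilises. This gives $\theta(N) = N$, which is exactness at the remaining vertex.
\end{proof}

\end{document}
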